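\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Symp}{\operatorname{Symp}}

\begin{document}

\title[Lagrangian surfaces and the word problem]{Lagrangian embeddings of closed surfaces\\ and the word problem in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed connected surface. We prove that there is an algorithm deciding whether a closed symplectic $4$-manifold contains a Lagrangian copy of $S$ if and only if $S$ has a Lagrangian embedding in $\R^4$, in which case the answer is always yes. For the Klein bottle and for orientable surfaces of genus at least two, the problem is unsolvable already for surface bundles over surfaces. We encode the word problem of a group in the monodromy of a Lefschetz fibration. A trivial word produces the required Lagrangian by parallel transport, and a non-trivial word excludes it from every homology class.
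\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The closed connected surfaces with a Lagrangian embedding in $\R^4$ are the torus and the non-orientable surfaces whose Euler characteristic is negative and divisible by $4$. The non-orientable examples are due to Givental \cite{Gi} and the congruence to Audin \cite{Au}. The last open case, the Klein bottle, was excluded by Shevchishin \cite{Sh}, and then by Nemirovski \cite{Ne}.

By Darboux's theorem, the surfaces on this list occur in every symplectic $4$-manifold. For any other surface the answer depends on the ambient manifold. The known results concern mainly rational, ruled and Calabi--Yau manifolds: see \cite{LW} for spheres, \cite{SS} for projective planes, \cite{Ev,AE,DHN} for Klein bottles, and \cite{DHL} for higher non-orientable genus. In a general manifold, the theorem of Auroux, Mu\~noz and Presas \cite{AMP} turns a Lagrangian into a feature of the monodromy of a Lefschetz pencil. Shevchishin's proof follows this route, and one may ask whether it leads to a general solution of the embedding problem. We show that no general solution exists for any surface outside the list.

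\begin{thm}[Main theorem]\label{main}
For a closed connected surface $S$ the following are equivalent.
\begin{enumerate}
\item There is an algorithm which decides whether a given closed symplectic $4$-manifold contains an embedded Lagrangian surface diffeomorphic to $S$.
\item $S$ has a Lagrangian embedding in $\R^4$.
\end{enumerate}
\end{thm}

This follows from a more precise statement. In \S\ref{words} we fix a finitely presented group $G$ and a set of \emph{test words} in its generators. No algorithm decides whether a test word is trivial in $G$. We call a symplectic form on a Lefschetz fibration \emph{compatible} if the fibres are symplectic.

\begin{thm}\label{family}
Suppose that $S$ has no Lagrangian embedding in $\R^4$. From a test word $w$ one can construct a closed Lefschetz fibration $X_w\to B$ and a compatible symplectic form $\omega_w$ with the following properties.
\begin{enumerate}
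\item If $w=1$ in $G$, then $(X_w,\omega_w)$ contains a Lagrangian copy of $S$.
\item If $w\ne1$ in $G$, then $X_w$ contains no Lagrangian copy of $S$ for any compatible symplectic form.
\end{enumerate}
The fibre, the base and the number of singular fibres do not depend on $w$. If $\chi(S)$ is even and non-positive, there are no singular fibres and $X_w$ is aspherical.
\end{thm}

A Lefschetz fibration is specified by finitely many words in Dehn twists. Thus no algorithm reads the monodromy and decides whether some compatible form admits a Lagrangian $S$. The conclusion is the same when the form is part of the input, given by a finite atlas with computable transition maps and coefficients. Indeed, $(X_w,\omega_w)$ is glued from finitely many pieces independent of $w$. The gluing maps are compositions, dictated by $w$, of finitely many fixed diffeomorphisms. The fixed data come from explicit formulas, partitions of unity and flows of vector fields, so they can be chosen computable.

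Evans \cite{Ev} asks for the least genus of a non-orientable Lagrangian in a given class of $H_2(X;\Z_2)$. Since this group is finite, the case $S=\RP^2$ gives:

\begin{cor}
The minimal non-orientable Lagrangian genus of a $\Z_2$-homology class in a closed symplectic $4$-manifold is not computable.
\end{cor}

For the Klein bottle we need the following extension of Shevchishin's theorem, which we deduce from it.

\begin{thm}\label{inj}
Let $X$ be an oriented surface bundle whose fibre and base are closed oriented surfaces of genus at least two, with a compatible symplectic form. Then every embedded Lagrangian Klein bottle in $X$ is $\pi_1$-injective.
\end{thm}

\noindent\textbf{Remark.} The fundamental group of a surface bundle has solvable word problem, so Theorem \ref{family} does not rest on an unsolvable word problem in $\pi_1(X_w)$. Our manifolds do have large fundamental groups, however. We prove nothing about the problem restricted to simply connected or to K\"ahler manifolds.

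\subsection{Scheme of the proof}
Mihailova \cite{Mi} turned the word problem of $G$ into the membership problem for a finitely generated subgroup $H$ of a product of two free groups. We let this product act on a surface by area-preserving maps, and we put $H$ into the holonomy of a flat bundle. If $w=1$, a certain embedded path in the base has exactly the holonomy needed to close up a Lagrangian. The path may be very long, but flatness makes its length irrelevant.

For $w\neq1$ we construct a cohomology class $\alpha$ that vanishes on all surfaces of small genus. It rules out the homology class in which the Lagrangian would have appeared. The main task is to rule out all other classes as well. There are four cases.
\begin{itemize}
\item For the sphere, only the components of the singular fibres matter.
\item For odd $\chi(S)$, we make $\alpha$ agree with the Stiefel--Whitney class $w_2$ on all relevant classes.
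\item For orientable $S$ of genus at least two, and for non-orientable $S$ with $\chi(S)\equiv2\pmod 4$, we choose the rest of the monodromy at random in the Torelli group. The cup product and $\alpha$ then confine the surfaces of small genus to an isotropic subspace.
\item A Klein bottle may be null-homologous. Here we use Theorem \ref{inj} and pseudo-Anosov monodromy.
\end{itemize}

\subsection{Earlier unsolvability results}
Seidel \cite{Se} proved that a recognition problem for exact symplectic manifolds of high dimension is unsolvable. Kastenholz and Pedron \cite{KP} showed that the minimal genus of a homology class in a finite $2$-complex is not computable. The complex in \S\ref{complex} plays a role similar to theirs. Mihailova's subgroup is a standard source of unsolvable problems in mapping class groups and linear groups. Dong and Rauzy \cite{DR} recently applied it to the problem of detecting torsion, which also underlies \S\ref{klein}.

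\subsection{Notation}
Throughout, $\Sigma$ is a closed oriented surface of genus at least two with an area form $\sigma$ and a base point. We write $\Symp(\Sigma)$ for its group of area-preserving diffeomorphisms. The Dehn twist $T_c$ is always represented by an element of $\Symp(\Sigma)$ supported in a thin annulus around $c$. For a fibration $X\to B$ with fibre $\Sigma$ and a loop $\gamma$ in $B$, we denote by $X_\gamma$ the mapping torus over $\gamma$. All Lagrangians are embedded, and $[a,b]=aba^{-1}b^{-1}$.

\section{Lagrangian surfaces in fibred $4$-manifolds}

\subsection{Self-intersection and surgery}\label{surgery}
An oriented closed Lagrangian $L$ has $[L]^2=-\chi(L)$. For any closed Lagrangian, the Pontryagin square of its $\Z_2$-class is $\chi(L)$ modulo $4$, see \cite{Au}. In particular $w_2([L])=[L]^2\equiv\chi(L)\pmod 2$. The Pontryagin square of the reduction of an integral class is the square of that class modulo $4$.

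Lagrangian surgery \cite{LS,Po} removes a transverse double point and lowers $\chi$ by $2$. Suppose that we apply it at all intersection points of two connected oriented Lagrangians. The result is orientable if all the points have the same sign, and non-orientable otherwise.

\begin{lem}\label{finger}
If a connected symplectic $4$-manifold contains disjoint closed connected Lagrangians $L$ and $L'$, then it contains a connected non-orientable Lagrangian of Euler characteristic $\chi(L)+\chi(L')-4$.
\end{lem}

\begin{proof}
Thicken an arc from $L$ to $L'$ to a Lagrangian strip that meets each of them transversally in one point. In Weinstein coordinates $(q,p)$ near the strip, the arc is $[0,1]\times\{0\}$ in the $q$-plane, and $L,L'$ are the cotangent fibres over its ends.

Replace $L$ by the graph $q=\nabla\bigl(a(p_1)b(p_2)\bigr)$, where $a,b\ge0$ have small supports. Let $b$ have a non-degenerate maximum $1$ and no other critical point with $b>0$. Let $a$ be very small, with $-\varepsilon<a'<1+\varepsilon$, and let $a'$ take the value $1$ exactly twice, transversally. The new surface meets $L'$ in two transverse points of opposite signs. Perform surgery at both.
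\end{proof}

We can always take a small torus as $L'$, which lowers $\chi(L)$ by $4$.

\subsection{Flat bundles and fibre sums}
A homomorphism $\rho:\pi_1(B)\to\Symp(\Sigma)$ defines a flat bundle over $B$. Its symplectic form is the sum of $\sigma$ and an area form of $B$. Parallel transport of an embedded circle along an embedded arc sweeps out a Lagrangian cylinder. If the holonomy along an embedded loop maps the circle to itself, we obtain a Lagrangian torus or Klein bottle, according as the orientation of the circle is preserved or reversed.

Suppose that two fibrations have symplectic forms which are products near chosen regular fibres. For any area-preserving identification of these fibres, the fibre sum has a symplectic form that is a product over the neck. Lagrangians swept out by parallel transport can be joined across the neck whenever their circles agree.

Let $M'$ be obtained from a closed oriented surface $M$ by attaching a tube. Let $\mu$ be the meridian of the tube, and let $\lambda$ be an embedded based loop running once over it. Killing $\mu$ gives a homomorphism $\pi_1(M')\to\pi_1(M)*\langle\lambda\rangle$. Sliding one foot of the tube along a loop proves the following.

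\begin{lem}\label{slide}
For every $\gamma\in\pi_1(M)$ there is a diffeomorphism of $M'$ which is the identity near $\mu$ and near the base point, and which induces the identity on $\pi_1(M)$ and $\lambda\mapsto\lambda\gamma$. In particular, $\lambda\gamma$ is represented by an embedded loop that meets $\mu$ once and agrees with $\lambda$ near the base point. \qed
\end{lem}

\subsection{Lagrangian caps}\label{caps}
Let $c\subset\Sigma$ be an essential separating circle. Join $c$ by an arc to a disjoint one-holed subsurface of genus $3$, and let $N$ be a regular neighbourhood of the union. Then $N$ has two boundary circles, one of them parallel to $c$, and $\Sigma\setminus N$ has two components. Let $\eta$ be an arc from one component to the other. Let $\Mod(N)$ be the mapping class group of $N$ relative to its boundary. Denote by $\Gamma(N)$ the subgroup acting trivially on $H_1(\Sigma,\partial\eta;\Z_2)$. It has finite index and contains $T_c$.

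\begin{lem}\label{Zlem}
There are Lefschetz fibrations $Z^1(c)$ and $Z(c)$ over closed surfaces, with fibre $\Sigma$ and all vanishing cycles equal to $c$, such that:
\begin{enumerate}
\item $Z^1(c)$ has one singular fibre and monodromy in $\Mod(N)$;
\item $Z(c)$ has at least one singular fibre and monodromy in $\Gamma(N)$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\Mod(N)$ is perfect \cite{Ha}, so $T_c$ is a product of commutators. This relation defines $Z^1(c)$. Let $j$ be the index of $\Gamma(N)$. The transfer from $\Mod(N)$ to the abelianisation of $\Gamma(N)$ is trivial, and it sends the central element $T_c$ to $T_c^j$ (compare \cite{Pu}). Hence $T_c^j$ is a product of commutators in $\Gamma(N)$, and this defines $Z(c)$.
\end{proof}

\begin{lem}\label{caplem}
Let $Z$ be $Z^1(c)$ or $Z(c)$.
\begin{enumerate}
\item Let $b\subset\Sigma$ be an embedded circle isotopic to $c$. Then $Z$ has a compatible form, a product near a regular fibre $(\Sigma,\sigma)$, for which a Lagrangian thimble ends exactly on $b$.
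\item Suppose that $c$ bounds a pair of pants together with separating circles $c_1,c_2$. Then $Z$ has a compatible form, a product near two regular fibres $(\Sigma,\sigma)$, and a Lagrangian two-holed projective plane lying over an arc between these fibres. Its boundary consists of a circle $b_1$ isotopic to $c_1$ in one fibre and a circle $b_2$ isotopic to $c_2$ in the other.
\end{enumerate}
\end{lem}

\begin{proof}
We use the Thurston--Gompf construction \cite[Theorem 10.2.18 and its proof]{GS}. It starts from any class in $H^2(Z;\R)$ that is positive on all components of fibres. After rescaling, it yields a compatible form with the same periods on these components. The form can be taken to be a product near finitely many given regular fibres. In coordinates near a critical point in which the projection is $(x,y)\mapsto xy$, it is a positive combination of the standard form and the pull-back of the standard area form. In particular, the real plane is Lagrangian there.

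(1) The fibre class and one component from each singular fibre are linearly independent in $H_2(Z;\R)$. So we can prescribe the areas of the two components of a singular fibre to be the areas of the two sides of $b$. The vanishing cycle then cuts $\Sigma$ into pieces with these areas. By Moser's theorem, an area-preserving map isotopic to the identity takes it to $b$.

(2) In one singular fibre choose two embedded loops through the node, one in each component, agreeing near the node with the real axes. On the side containing the pair of pants, take the image of an arc from $c$ to itself that separates $c_1$ from $c_2$. On the other side, take the boundary of a small disc. Transport these loops, away from the node, along a short interval of the real axis of the base. The real plane is invariant under this transport, so together with it they sweep out a smooth Lagrangian surface.

The projection of this surface to the interval has one critical point, a saddle, and every regular level is a single circle. Hence the surface is a two-holed projective plane. Each regular level is isotopic to the chosen arc closed up by one half of $c$. Passing the saddle inserts a half twist along $c$, which exchanges the two halves. The two ends are therefore isotopic to $c_1$ and $c_2$. Continue them by parallel transport to the two chosen fibres.
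\end{proof}

\subsection{Klein bottles in surface bundles}

\begin{proof}[Proof of Theorem \ref{inj}]
Let $K\subset X$ be a Lagrangian Klein bottle, with $\pi_1(K)=\langle a,b\mid aba^{-1}=b^{-1}\rangle$. A non-trivial normal subgroup of $\pi_1(K)$ contains some $a^{2i}b^j\neq1$, hence also $a^{4i}$ and $b^{2j}$. The group $\pi_1(X)$ is torsion-free. So if $K$ is not $\pi_1$-injective, then $b$ has trivial image and $K$ lifts to a covering $X'$ with cyclic fundamental group.

The covering $X'$ fibres over $\R\times\Lambda$, where $\Lambda$ is $\R$ or $S^1$. Its fibre $\Sigma'$ is a plane or a cylinder, and it is a plane when $\Lambda=S^1$. Symplectic parallel transport is complete, because it is lifted from $X$. Trivialise $X'$ over $\{0\}\times\Lambda$ by area-preserving maps. For $\Lambda=\R$ use parallel transport. For $\Lambda=S^1$ use that $\Sigma'$ has infinite area, so that it is a standard plane and $\Symp(\Sigma')$ is connected. Extend the trivialisation by parallel transport in the $\R$-direction.

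With coordinates $(s,t)$ on the base, the symplectic form becomes $\sigma+\beta\wedge dt$. Here $\beta$ is a closed $1$-form on each slice $t=\mathrm{const}$, and $\beta(\partial_s)\ne0$ everywhere. The form $\beta$ is exact on each slice: either the slice is contractible, or $\beta$ vanishes on the fibre $s=0$. So the symplectic form is $\sigma+dh\wedge dt$ for a function $h$ with $\partial_sh\neq0$. Then $(x,s,t)\mapsto(x,h,t)$ is a symplectic embedding of $X'$ into the product $\Sigma'\times(\R\times\Lambda)$. Compact subsets of each factor have area-preserving embeddings in $\R^2$. We obtain a Lagrangian Klein bottle in $\R^4$, contrary to \cite{Sh,Ne}.
\end{proof}

We say that an automorphism of $\pi_1(\Sigma)$ is \emph{reversing} if it sends some non-trivial element to a conjugate of its inverse.

\begin{lem}\label{three}
An automorphism acting trivially on $H_1(\Sigma;\Z_3)$ is not reversing.
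\end{lem}

\begin{proof}
Put $\pi^1=\pi_1(\Sigma)$ and $\pi^{j+1}=[\pi^1,\pi^j](\pi^j)^3$. Surface groups are residually finite $3$-groups, so every $b\ne1$ has non-zero image in some $\pi^j/\pi^{j+1}$. The given automorphism and all inner automorphisms act trivially on this $\Z_3$-vector space, in which $b\neq-b$.
\end{proof}

\begin{cor}\label{rev}
If a bundle as in Theorem \ref{inj} contains a Lagrangian Klein bottle, then some element of its monodromy group is reversing.
\end{cor}

\begin{proof}
There are $a,b\in\pi_1(X)$ with $aba^{-1}=b^{-1}\ne1$. By Lemma \ref{three}, applied to the base, $b$ projects trivially. So $b\in\pi_1(\Sigma)$, and conjugation by $a$ is the required monodromy.
\end{proof}

\section{The word problem in mapping class groups}

\subsection{Test words}\label{words}
Let $G_0$ be a finitely presented group with unsolvable word problem \cite{Bo}, and put $G=\Z*G_0$. Choose generators $a_1,\dots,a_n$ of $G$ such that $a_1$ generates $\Z$ and the others generate $G_0$. Let $F$ be the free group on these letters. A \emph{test word} is a word $w=[a_1,v]$, where $v$ is a word in $a_2,\dots,a_n$. We call it \emph{trivial} if $w=1$ in $G$. This happens exactly when $v=1$ in $G_0$, so it is undecidable. A non-trivial test word has infinite order in $G$.

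Mihailova's subgroup is
\[
H=\{(u,u')\in F\times F:\ u=u'\text{ in }G\}.
\]
It is generated by the pairs $(a_j,a_j)$ and the pairs $(1,r)$ with $r$ a defining relator. List them as $h_1,\dots,h_m$. We may add copies of the identity to make $m$ as large as we wish. If $w$ is non-trivial, then $(1,w)\notin H$. If $w$ is trivial, then
\begin{equation}\label{comm}
(1,w)=[(a_1,a_1),(1,v)]\in[H,H].
\end{equation}

\subsection{A class that vanishes on surfaces of small genus}\label{complex}
Embed $G$ in a group $\hat G$ in which every element is a commutator. The group of all permutations of $G$ will do \cite{Or}. Fix $\ell\ge1$. Let $\Pi$ be the free product of $\hat G$ with the free group on letters $t_i,z_i,\xi_i,\zeta_i$, $1\le i\le\ell$. Let $Y^0=K(\Pi,1)$ be the wedge of $K(\hat G,1)$ with $4\ell$ circles. For a non-trivial test word $w$, form $Y$ by attaching two $2$-cells to $Y^0$ along
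\[
R_w=\prod_{i=1}^\ell t_iwt_i^{-1}\,z_iw^{-1}z_i^{-1},
\qquad R'=\prod_{i=1}^\ell[\xi_i,\zeta_i].
\]
Let $\alpha\in H^2(Y,Y^0;\Z)$ take the value $1$ on both cells. We also write $\alpha$ for its image in $H^2(Y)$.

\begin{lem}\label{genus}
The space $Y$ is aspherical. Let $\kk$ be a field, $S$ a closed connected $\kk$-oriented surface, and $h:S\to Y$ a map with $\alpha(h_*[S])\ne0$ in $\kk$. Then $\chi(S)\le2-2\ell$.
\end{lem}

\begin{proof}
Let $D$ be a sphere with $2\ell$ holes. Form $Y_1$ by attaching $D$ to $K(\hat G,1)$ along $\ell$ copies of $w$ and $\ell$ copies of $w^{-1}$. Then $Y$ is homotopy equivalent to the wedge of $Y_1$, a circle, and a closed surface of genus $\ell$. Since $w$ has infinite order, $Y_1$ is a graph of aspherical spaces with $\pi_1$-injective edge circles. Hence $Y_1$ and $Y$ are aspherical, and these circles are $\pi_1$-injective in $Y_1$.

By Poincar\'e--Lefschetz duality, a proper map of compact connected surfaces whose degree is non-zero in $\kk$ is onto on $H_1(\,\cdot\,;\kk)$. This proves the claim if $h$ has non-zero degree over the closed surface.

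Otherwise we project to $Y_1$ and assume that $h:S\to Y_1$ has non-zero degree over $D$. Let $D'$ be a slightly smaller copy of $D$, and make $h$ transverse to $\partial D'$. A circle of $h^{-1}(\partial D')$ that bounds a disc in $S$ can be removed by a homotopy, by $\pi_1$-injectivity and asphericity. When no such circle is left, $h^{-1}(\partial D')$ cuts $S$ into pieces of non-positive Euler characteristic. One of them maps to $D'$ with non-zero degree, so its Euler characteristic is at most $\chi(D')=2-2\ell$.
\end{proof}

\subsection{Labelled surfaces}\label{labelled}
Take a closed surface of genus $4\ell+1$ with two disjoint discs, indexed by $\epsilon=0,1$, and a base point outside them. In the disc with index $\epsilon$, replace $n$ small discs by one-holed tori $U_{\epsilon1},\dots,U_{\epsilon n}$. Call the result $\Sigma^-$. Attach a tube with one foot in each of the two discs, and call the result $\Sigma_0$. Let $P_\epsilon\subset\Sigma_0$ be the planar surface that remains of the disc with index $\epsilon$. Let $\delta$ be the meridian of the tube and $s$ a based loop running once over it. Killing $\delta$ maps $\pi_1(\Sigma_0)$ onto $\pi_1(\Sigma^-)*\langle s\rangle$.

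Choose standard loops $\gamma_{\epsilon j}$ in $P_\epsilon$ from the foot around $\partial U_{\epsilon j}$, and join them to the base point along $s$. The slide of the foot along $\gamma_{\epsilon j}$ is represented by $(T_{\gamma'}T_{\delta}^{-1}T_{\gamma}^{-1})^{\pm1}$. Here $\gamma$ is parallel to $\partial U_{\epsilon j}$, the circle $\delta$ is pushed into $P_\epsilon$, and $\gamma'$ is their band sum. This map is supported in $P_\epsilon$. It is the product of a bounding pair map and a separating twist, so it lies in the Torelli group. Since $P_0$ and $P_1$ are disjoint, the slides define a homomorphism
\[
\Psi:F\times F\longrightarrow\Symp(\Sigma_0).
\]
With suitable signs, $\Psi(u,u')$ induces the identity on $\pi_1(\Sigma^-)$ and
\begin{equation}\label{action}
s\longmapsto u(\gamma_{01},\dots,\gamma_{0n})^{-1}\cdot s\cdot u'(\gamma_{11},\dots,\gamma_{1n}).
\end{equation}
We abbreviate $\Psi_w=\Psi(1,w)$.

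Define $f:\pi_1(\Sigma_0)\to\Pi$ by $f(\delta)=f(s)=1$ and $f(\gamma_{\epsilon j})=a_j$. This extends over the tori $U_{\epsilon j}$ because every element of $\hat G$ is a commutator. For the same reason, one of the $4\ell+1$ outer handles can be used to satisfy the surface relation. On each remaining handle send one generator to $1$ and the other to one of the free letters of $\Pi$. Denote these $4\ell$ loops by the same letters $t_i,z_i,\xi_i,\zeta_i$. The element
\[
\varrho=\prod_{i=1}^\ell[t_ist_i^{-1},z_it_i^{-1}]
=\prod_{i=1}^\ell t_ist_i^{-1}z_is^{-1}z_i^{-1}\in\pi_1(\Sigma_0)
\]
satisfies, by \eqref{action},
\begin{equation}\label{rho}
f(\varrho)=1,\qquad f(\Psi_w\varrho)=R_w.
\end{equation}

A \emph{stabilisation} $\Sigma$ is obtained from $\Sigma_0$ by repeatedly replacing small discs by one-holed surfaces, away from $P_0\cup P_1$ and the base point. We call the added surfaces \emph{blank}. Collapsing them extends $f$ to $\pi_1(\Sigma)$, and the same Dehn twists define $\Psi:F\times F\to\Symp(\Sigma)$. We also write $f$ for a corresponding map $\Sigma\to Y^0$.

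\begin{lem}\label{curves}
\begin{enumerate}
\item Some stabilisation contains an embedded circle $e$ that collapses to $\varrho$, and an embedded circle $q$ in a blank subsurface that meets $e$ transversally once.
\item Some stabilisation contains disjoint one-holed subsurfaces of genus $\ell$ whose boundaries $c_1$ and $c_2$ collapse to $\prod[\xi_i,\zeta_i]$ and to $\varrho$.
\end{enumerate}
All these curves can be taken to miss the base point, the statements being understood up to conjugacy.
\end{lem}

\begin{proof}
For (1), add one tube and apply Lemma \ref{slide}. For (2), start from two small discs and attach $2\ell$ bands to each so as to get one-holed surfaces of genus $\ell$. Let every band run over a new tube of its own. By Lemma \ref{slide}, sliding the feet of these tubes makes the core loops of the bands collapse to any prescribed elements. Both target elements are products of $\ell$ commutators.
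\end{proof}

Now let $w$ be non-trivial, and let $\bar f:\pi_1(\Sigma)\to\pi_1(Y)$ be induced by $f$. If $\bar f$ kills a loop $c$, then $f(c)\subset Y^0$ bounds a disc in $Y$, unique up to homotopy. Let $\nu(c)$ be the value of $\alpha$ on this disc. Let $c_3$ be a band sum of $c_1$ and $c_2$ along an arc outside the two subsurfaces, so that $c_1,c_2,c_3$ are separating and bound a pair of pants. By \eqref{rho},
\begin{equation}\label{nu}
\nu(e)=\nu(c_2)=0,\qquad
\nu(\Psi_we),\ \nu(\Psi_wc_2),\ \nu(c_1),\ \nu(c_3)\in\{\pm1\}.
\end{equation}

A based diffeomorphism $\varphi$ \emph{preserves} $f$ if $f\circ\varphi_*=f$, and likewise for $\bar f$. By \eqref{action}, the group $\Psi(H)$ preserves $f$. Suppose that $\varphi$ is supported in a connected subsurface that misses the base point and whose fundamental group is killed by $f$. Then $\varphi$ preserves $f$, because the map $f$ can be made constant on this subsurface. The same holds for $\bar f$.

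\begin{lem}\label{extend}
Let $X\to B$ be a Lefschetz fibration with fibre $\Sigma$ and a section through the base point. Suppose that the monodromy preserves $\bar f$ and that $\bar f$ kills the vanishing cycles. Then $f$ extends to a map $X\to Y$ that is null-homotopic on the section. The pull-back $\alpha_X$ of $\alpha$ has the following properties.
\begin{enumerate}
\item $\alpha_X([\Sigma])=0$.
\item On a component of a singular fibre with separating vanishing cycle $c$, it takes the value $\pm\nu(c)$.
\item It vanishes on $X_\gamma$ if the monodromy along $\gamma$ preserves $f$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B^\circ$ be the set of regular values. The group $\pi_1(X)$ is the quotient of $\pi_1(\Sigma)\rtimes\pi_1(B^\circ)$ by the vanishing cycles and the loops around the critical values. Extend $\bar f$ by sending $\pi_1(B^\circ)$ to $1$, and use that $Y$ is aspherical. The fibre maps into $Y^0$, which gives (1). A component of a singular fibre is homologous to one side of $c$ together with the thimble, which gives (2). In (3) the homomorphism on $\pi_1(X_\gamma)$ factors through $\Pi$, so the map on $X_\gamma$ is homotopic into $Y^0$.
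\end{proof}

\subsection{Cup products and the Johnson homomorphism}
Let $\kk=\Z_p$ for a prime $p$. Let $\varphi$ be a based diffeomorphism acting trivially on $H_1(\Sigma;\kk)$. Each $u\in H^1(\Sigma;\kk)$ has a unique extension to the mapping torus that vanishes on the circle through the base point. Evaluating triple cup products of these extensions gives a trilinear form $\tau(\varphi)$ on $H^1(\Sigma;\kk)$. The classes also extend over the corresponding bundle on a pair of pants, so $\tau(\varphi\psi)=\tau(\varphi)+\tau(\psi)$.

On the Torelli group, $\tau$ is the Johnson homomorphism reduced modulo $p$, see \cite{J1,J2}. Thus it vanishes on separating twists. If $\gamma$ and $\gamma'$ cobound a subsurface that misses the base point and has symplectic basis $y_j,y_j'$, then
\begin{equation}\label{johnson}
\tau(T_\gamma T_{\gamma'}^{-1})=\pm[\gamma]\wedge\textstyle\sum_jy_j\wedge y_j'\ \in\ \Lambda^3H_1(\Sigma;\kk).
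\end{equation}

\begin{lem}\label{realise}
Let $\Sigma_*\subset\Sigma$ be a connected subsurface containing a blank subsurface $Q$. Let $L$ and $K$ be the images of $H_1(\Sigma_*;\kk)$ and $H_1(Q;\kk)$ in $H_1(\Sigma;\kk)$. Every element of $L\wedge K\wedge K$ equals $\tau(\theta)$ for some $\theta\in\Symp(\Sigma)$ that lies in the Torelli group, is supported in $\Sigma_*$ away from the base point, and preserves $f$.
\end{lem}

\begin{proof}
Take a one-holed torus in $Q$ with symplectic basis $y,y'$, and a disjoint embedded circle $\gamma\subset\Sigma_*$. Let $\gamma'$ be a band sum of $\gamma$ with the boundary of the torus. The two circles become parallel when the torus is collapsed, so $T_\gamma T_{\gamma'}^{-1}$ preserves $f$. Its image under $\tau$ is $\pm[\gamma]\wedge y\wedge y'$. The classes $[\gamma]$ span $L$ modulo $y,y'$, and the elements $y\wedge y'$ span $\Lambda^2K$.
\end{proof}

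\section{Proof of the main result}

Fix a closed connected surface $S$ with no Lagrangian embedding in $\R^4$. Put $b=2-\chi(S)$, and choose $\ell$ and $m$ with $2\ell>b$ and $2m>b$. By Lemma \ref{genus}, a class $\alpha_X$ as in Lemma \ref{extend} vanishes on every image of $S$, with coefficients in any field over which $S$ is orientable.

In the first two cases we use the following flat bundle $W$. Its base has genus $m+1$. On the $i$-th handle, $1\le i\le m$, the holonomy is $\Psi(h_i)$ along the longitude and trivial along the meridian. On the last handle it is trivial. Trivialise $W$ over a disc around the base point. All fibre sums with $W$ are made over points of this disc. Apply Lemma \ref{slide} to the last handle and delete a short segment from the resulting loop. For two fixed points of the disc, we obtain:
\begin{equation}\label{arc}
\text{every element of $\Psi(H)$ is the transport along an embedded arc joining them.}
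\end{equation}
As the fibre we take the stabilisation from Lemma \ref{curves}(2), with one more blank subsurface of genus $3$ disjoint from $c_1,c_2,c_3$. We use this subsurface to form the surfaces $N$ of \S\ref{caps}, away from the base point.

\subsection{The sphere}
Take two copies of $Z^1(c_2)$ with thimbles ending on $c_2$, as in Lemma \ref{caplem}(1). Let $X_w$ be their fibre sum with $W$ at the two points of \eqref{arc}, the first glued by the identity and the second by $\Psi_w$. If $w$ is trivial, then $\Psi_w\in\Psi(H)$. By \eqref{arc}, a cylinder joins the two thimbles into a Lagrangian sphere.

Let $w$ be non-trivial. The homomorphism $\bar f$ kills the fundamental groups of $N$ and $\Psi_w(N)$, so Lemma \ref{extend} applies. Let $A$ and $A'$ be components of the first and the second singular fibre. By \eqref{nu}, $\alpha_X(A)=0$ and $\alpha_X(A')=\pm1$.

A sphere in $X_w$ lifts to the pull-back of $X_w$ over the universal covering of the base. This pull-back is homotopy equivalent to $\Sigma$ with $2$-cells attached along separating circles. Its second homology is therefore generated by the components of fibres. So the class of the sphere in $X_w$ has the form $\kappa[\Sigma]+aA+a'A'$. Since $\alpha_X$ vanishes on it, $a'=0$. Its square is then $-a^2\neq\pm2$, and the sphere is not Lagrangian.

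\subsection{Odd Euler characteristic}
Equip $Z(c_3)$ with the two-holed projective plane of Lemma \ref{caplem}(2), with boundary circles $b_1,b_2$. Cap off $b_1$ by a fibre sum with $Z(c_1)$, using Lemma \ref{caplem}(1). This leaves a Lagrangian M\"obius band with boundary $b_2$. Glue the result to $W$ by the identity at the first point of \eqref{arc}. At the second point glue, by $\Psi_w$, a copy of $Z(c_2)$ with a thimble ending on $b_2$. Finally, at two further points close to each other, glue by the identity two more copies of $Z(c_1)$ whose thimbles join into a Lagrangian sphere. Call the result $X_w$.

If $w$ is trivial, then \eqref{arc} joins the M\"obius band and the thimble of $Z(c_2)$ into a Lagrangian $\RP^2$, disjoint from the sphere. Lemma \ref{finger}, applied to these two surfaces, gives Euler characteristic $-1$. Applying it repeatedly with small tori gives every smaller odd value. So $X_w$ contains a Lagrangian $S$.

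Let $w$ be non-trivial. Lemma \ref{extend} applies as before. We use $\Z_2$-coefficients.

\begin{lem}\label{w2}
The classes $w_2(X_w)$ and $\alpha_X$ agree on every $x\in H_2(X_w;\Z_2)$ with $x\cdot[\Sigma]=0$.
\end{lem}

\begin{proof}
Such an $x$ comes from the complement of a regular fibre. Up to homotopy, this complement consists of the mapping tori $X_\gamma$ over the standard handle loops $\gamma$, glued along one fibre, together with the thimbles. All monodromies act trivially on $H_1(\Sigma;\Z_2)$, and all vanishing cycles separate. So $x$ is a sum of components of singular fibres and of classes in the $X_\gamma$.

A component of a singular fibre has square $-1$, so $w_2$ takes the value $1$ on it. The vanishing cycles are $c_1$, $c_3$ and $\Psi_wc_2$. By \eqref{nu}, $\alpha_X$ takes the value $1$ as well.

Each $X_\gamma$ is an orientable $3$-manifold with trivial normal bundle, so $w_2$ vanishes on it. If $\gamma$ comes from $W$, then $\alpha_X$ vanishes on $X_\gamma$ by Lemma \ref{extend}(3). Otherwise the monodromy $\varphi$ lies in $\Gamma(N)$ for a subsurface $N$ whose fundamental group is killed by $\bar f$. Deform $f$ in $Y$ to be constant on $N$. Up to homotopy, the map $X_\gamma\to Y$ then factors through $\Sigma/N$, a wedge of two closed surfaces. Hence $\alpha_X|_{X_\gamma}$ is dual to a combination of the two constant sections through the ends of the arc $\eta$. As it vanishes on the fibre, it is dual to a multiple of their sum. That sum is homologous to the cycle $\eta+\varphi(\eta)$ in $\Sigma$, which is null-homologous by the definition of $\Gamma(N)$.
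\end{proof}

The base of $X_w$ has first Betti number greater than $b$. So every map of $S$ to the base has even degree, that is, $[S]\cdot[\Sigma]=0$. Lemma \ref{w2} gives $w_2([S])=\alpha_X([S])=0$. A Lagrangian copy of $S$ would have $w_2([S])=1$.

\subsection{Orientable surfaces, and Euler characteristic $2$ modulo $4$}
If $S$ is orientable of genus $g\ge2$, choose a prime $p$ not dividing $2g-2$. If $S$ is non-orientable with $\chi(S)\equiv2\pmod4$, put $p=2$. Let $\kk=\Z_p$.

\subsubsection*{The bundle}
Start from the stabilisation of Lemma \ref{curves}(1). Choose parallel meridians $\delta_0,\dots,\delta_m$ of the tube of $\Sigma_0$, in this order and outside $P_0\cup P_1$. We call the components of the complement of $P_0\cup P_1\cup\delta_0\cup\dots\cup\delta_m$ \emph{regions}. In every region insert a blank subsurface of a large genus $d$, away from $e\cup q$. The result is our fibre $\Sigma$. The homology groups of the regions together span $\delta^\perp\subset H_1(\Sigma;\kk)$.

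Put $\beta_i=T_{\delta_{i-1}}T_{\delta_i}^{-1}$ for $1\le i\le m$. These maps lie in the Torelli group and preserve $f$. They commute with each other and with the image of $\Psi$. Below we choose maps $\theta_0,\dots,\theta_m$ by means of Lemma \ref{realise}, as follows.
\begin{itemize}
\item For $i\ge1$, $\theta_i$ is a product of one map in each region. Its support misses those of $\Psi$ and of the $\beta_j$, so it commutes with them.
\item $\theta_0$ is supported in $\Sigma\setminus e$. We use here the genus $d$ blank subsurface of the region that contains the base point.
\end{itemize}

The circles $e$ and $q$ are non-separating. By Moser's theorem there is an area-preserving map $\phi$, supported in a regular neighbourhood of $e\cup q$, with $\phi(q)=e$. If $S$ is orientable, let $\iota$ be the identity. Otherwise let $\iota$ be an area-preserving representative of $(T_qT_e)^3$, supported in the same neighbourhood, that maps $e$ to itself and reverses its orientation. In both cases $\iota$ acts trivially on $H_1(\Sigma;\kk)$. Define
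\[
\Theta_w=(\Psi_w\phi\Psi_w^{-1})\,\phi^{-1}\,\iota\,\theta_0.
\]
Since $\Psi_w$ fixes $q$, we have
\begin{equation}\label{Theta}
\Theta_w(e)=\Psi_w(e).
\end{equation}
Both $\Psi_w$ and $\phi\Psi_w^{-1}\phi^{-1}$ are commutators in the Torelli group. Hence $\Theta_w$ acts trivially on $H_1(\Sigma;\kk)$, and $\tau(\Theta_w)=\tau(\iota)+\tau(\theta_0)$ does not depend on $w$.

Let $B$ have genus $m+1$, with standard loops $\lambda_i,\mu_i$, $0\le i\le m$. Let $X=X_w$ be the flat bundle with holonomy
\[
\rho(\lambda_0)=\Theta_w,\quad\rho(\mu_0)=\mathrm{id},\qquad
\rho(\lambda_i)=\theta_i,\quad\rho(\mu_i)=\Psi(h_i)\beta_i\quad(i\ge1).
\]
The two maps on each handle commute, so $\rho$ is a homomorphism.

\subsubsection*{Trivial words}
Let $w$ be trivial. The $\beta_i$ cancel in commutators, so by \eqref{comm} the map $\Psi_w$ lies in the group generated by $\rho(\mu_1),\dots,\rho(\mu_m)$. By Lemma \ref{slide}, there is an embedded loop that meets $\mu_0$ once and has holonomy conjugate to $\Psi_w^{-1}\Theta_w$. By \eqref{Theta} it carries a Lagrangian $L$. This is a torus if $S$ is orientable and a Klein bottle otherwise. Its fibre circle is non-separating. Over $\mu_0$, every embedded circle of $\Sigma$ gives a Lagrangian torus.

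In the orientable case, choose this torus to meet $L$ transversally in $g-1$ points of the same sign. Surgery gives an orientable Lagrangian of genus $g$. In the non-orientable case, choose it to meet $L$ once. Surgery gives a non-orientable Lagrangian with $\chi=-2$, and Lemma \ref{finger} gives $\chi=-6,-10,\dots$. So $X_w$ contains a Lagrangian $S$.

\subsubsection*{The choice of the maps $\theta_i$}
The \emph{rank} of $x\in H_2(X;\kk)$ is the rank of the bilinear form $(u',u'')\mapsto\langle u'\cup u'',x\rangle$ on $H^1(X;\kk)$. A class represented by a map of $S$ has rank at most $\dim H^1(S;\kk)=b$.

The base point gives a section of $X$. We identify $H^1(\Sigma;\kk)$ with the space of classes on $X$ that vanish on the section. By the Leray--Hirsch theorem and Poincar\'e duality, every $x\in H_2(X;\kk)$ is a multiple of the section plus a class
\begin{equation}\label{x}
\kappa[\Sigma]+\sum_{i=0}^m u_i\cap[X_{\lambda_i}]+\sum_{i=0}^m v_i\cap[X_{\mu_i}],
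\qquad u_i,v_i\in H^1(\Sigma;\kk).
\end{equation}
Let $\delta^*,e^*\in H^1(\Sigma;\kk)$ be the Poincar\'e duals of $\delta$ and $e$.

\begin{prop}\label{rank}
For large $d$ one can choose $\theta_0,\dots,\theta_m$, independently of $w$, so that every class of rank at most $b$ has the form \eqref{x} with
\[
u_0\in\kk e^*,\qquad u_i\in\kk\delta^*\ \text{ and }\ v_i(\delta)=0\quad(i\ge1).
\]
\end{prop}

\begin{proof}
On the classes pulled back from $B$, the bilinear form of $x$ is the intersection form of $B$ times the coefficient of the section. Since $2(m+1)>b$, this coefficient vanishes. On $H^1(\Sigma;\kk)$ the bilinear form of the class \eqref{x} is, up to the signs of the terms,
\begin{equation}\label{form}
\kappa J+\sum_i\tau(\rho(\lambda_i))(u_i,\cdot\,,\cdot)+\sum_i\tau(\rho(\mu_i))(v_i,\cdot\,,\cdot),
\end{equation}
where $J$ is the intersection form of $\Sigma$. This expression does not depend on $w$.

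For each use of Lemma \ref{realise} in the definition of the $\theta_i$, choose the element of $L\wedge K\wedge K$ uniformly at random, independently of the others. Fix coefficients $(\kappa,u_i,v_i)$ such that $u_0\notin\kk e^*$, or $u_i\notin\kk\delta^*$ for some $i\ge1$. For the index $i$ in question, $u_i$ is non-zero on the space $L$ of one of the random choices that enter $\theta_i$. Take $y\in L$ with $u_i(y)=1$. Let $U$ be the space of classes in $H^1(\Sigma;\kk)$ that are supported in the corresponding blank subsurface and vanish on $y$. Then $2d-1\le\dim U\le2d$.

For $y',y''\in K$, the contraction of $y\wedge y'\wedge y''$ with $u_i$ restricts on $U$ to $y'\wedge y''$. So this random choice contributes to \eqref{form} a uniformly distributed alternating form on $U$. There are at most $p^{4db}$ bilinear forms of rank at most $b$ on $U$. Conditioning on all other choices, we see that \eqref{form} has rank at most $b$ with probability at most
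\[
p^{\,4db-(2d-1)(d-1)}.
\]
The number of regions does not depend on $d$, so there are only $p^{O(d)}$ tuples of coefficients. For large $d$ we can therefore fix the $\theta_i$ so that rank at most $b$ forces $u_0\in\kk e^*$ and $u_i\in\kk\delta^*$ for $i\ge1$. We also take $2d>b$.

For such $u_i$ the maps $\theta_i$ contribute nothing to \eqref{form}, because $\tau(\theta_0)\in\Lambda^3e^\perp$ and $\tau(\theta_i)\in\Lambda^3\delta^\perp$. Now restrict \eqref{form} to classes $u',u''$ supported in one genus $d$ blank subsurface. We take it either in the region containing the base point, or between $\delta_{j-1}$ and $\delta_j$.

By \eqref{johnson}, the $\Psi(h_i)$ contribute nothing, since their images under $\tau$ involve only $\delta$ and the homology of the stabilised tori $U_{\epsilon k}$. The map $\iota$ contributes nothing either. Indeed, on its mapping torus $u'\cup u''$ is dual to a multiple of a constant section. The complement of the support of $\iota$ is connected, so this section is homologous to the one through the base point.

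In the region of the base point only $\kappa J$ remains, so $\kappa=0$. Between $\delta_{j-1}$ and $\delta_j$, formula \eqref{johnson} for the $\beta_i$ then leaves $\pm v_j(\delta)J$. Hence $v_j(\delta)=0$.
\end{proof}

\subsubsection*{Non-trivial words}
Let $w$ be non-trivial. The maps $\phi$, $\iota$, $\theta_i$, $\beta_i$ and $\Psi(h_i)$ preserve $f$. The map $\Psi_w\phi\Psi_w^{-1}$ preserves $\bar f$, because it is supported near $\Psi_w(e)\cup q$. So Lemma \ref{extend} applies, and $\alpha_X$ vanishes on $[\Sigma]$, on all $X_{\mu_i}$, and on $X_{\lambda_i}$ for $i\ge1$.

Up to sign and a multiple of $[\Sigma]$, the class $e^*\cap[X_{\lambda_0}]$ is represented by the cylinder swept out by $e$ together with a chain in the fibre. The chain maps into $Y^0$. By \eqref{Theta}, the cylinder maps to a homotopy from $f(e)$ to $f(\Psi_we)$. Since $\pi_2(Y)=0$, formula \eqref{nu} gives
\[
\alpha_X\bigl(e^*\cap[X_{\lambda_0}]\bigr)=\pm\nu(\Psi_we)\pm\nu(e)=\pm1.
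\]

Let $x\in H_2(X;\kk)$ be represented by a map of $S$. It has the form given in Proposition \ref{rank}, and $\alpha_X(x)=0$ forces $u_0=0$. The remaining terms of \eqref{x} lie in mapping tori of Torelli elements. So they lift to integral classes of the same form, still with $u_i\in\Z\delta^*$ and $v_i(\delta)=0$ for $i\ge1$. Any two of these terms can be made disjoint by moving them in the base, except for $u_i\cap[X_{\lambda_i}]$ and $v_i\cap[X_{\mu_i}]$. The intersection number of those is $\pm\langle u_i\cup v_i,[\Sigma]\rangle=0$. Hence $x$ is the reduction of an integral class of square zero.

By \S\ref{surgery}, a Lagrangian $S$ would have square $\pm(2g-2)\ne0$ in $\kk$ in the orientable case, and Pontryagin square $2$ in the non-orientable case. So $X_w$ contains no Lagrangian $S$.

\subsection{The Klein bottle}\label{klein}
We use a theorem of Clay, Leininger and Mangahas \cite[Theorems 2.2 and 6.1]{CLM}. Consider finitely many essential non-annular subsurfaces, any two of which are disjoint or overlap, that is, intersect essentially without being nested. On each of them take a pseudo-Anosov map, extended by the identity. Then all sufficiently high powers of these maps generate the right-angled Artin group in which generators with disjoint supports commute. Moreover, an element is pseudo-Anosov on the whole surface if, for every conjugate of it and every word representing that conjugate, the supports of the letters fill the surface.

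Let $\Sigma$ have genus $4$. Let $r$ be a hyperelliptic involution, and take $\sigma$ to be $r$-invariant. Cut $\Sigma$ into two halves of genus $2$. In each half choose $n$ pairwise overlapping one-holed tori, and call these $2n$ subsurfaces $V_j$.

We may assume that $V_j$ and $r(V_k)$ fill $\Sigma$ for all $j,k$. Indeed, $r$ acts non-trivially on the space of projective measured laminations, in which the attracting laminations of pseudo-Anosov maps are dense. Take a pseudo-Anosov map whose attracting lamination $\mathcal L$ is not fixed by $r$, and apply a high power of it to all $V_j$. Then $\partial V_j$ is close to $\mathcal L$ and $r(\partial V_k)$ is close to $r\mathcal L$. No non-zero measured lamination has zero intersection with both $\mathcal L$ and $r\mathcal L$. By compactness, the two circles fill.

On each $V_j$ choose an area-preserving representative of a pseudo-Anosov class, for instance a suitable product of Dehn twists. Replace these maps by high powers that act trivially on $H_1(\Sigma;\Z_3)$. Together with $r$ they define a homomorphism
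\[
\Gamma=A*\langle r\mid r^2\rangle\longrightarrow\Symp(\Sigma),\qquad A=F\times F.
\]

\begin{lem}\label{onlyr}
An element of $\Gamma$ whose image is reversing is conjugate to $r$ in $\Gamma$.
\end{lem}

\begin{proof}
The index two subgroup $\Gamma_0=A*rAr$ acts trivially on $H_1(\Sigma;\Z_3)$, so by Lemma \ref{three} it has no reversing element. An element outside $\Gamma_0$ that is not conjugate to $r$ is conjugate to $ry_1\cdots ry_k$, with $k$ odd and $y_i\in A\setminus\{1\}$. The square of this word is cyclically reduced of length $2k$ in $A*rAr$. So every conjugate of the square involves generators of both factors. By the theorem quoted above, applied to the $V_j$ and the $r(V_j)$, the square is pseudo-Anosov. It therefore fixes no non-trivial conjugacy class of $\pi_1(\Sigma)$, whereas the square of a reversing element does.
\end{proof}

Put $y=(1,w)\in A$, and let $H_w\subset\Gamma$ be generated by $H$ and $ry$. Let $X_w$ be the flat bundle over a surface of genus $m+2$ with holonomies $h_1,\dots,h_m,ry,1$ along the longitudes and trivial holonomy along the meridians.

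If $w$ is trivial, then $r\in H_w$. By Lemma \ref{slide}, $r$ is the holonomy along an embedded loop. It maps some embedded circle to itself with reversed orientation, so $X_w$ contains a Lagrangian Klein bottle.

If $w$ is non-trivial, then $y\notin H$. Consider the surjection $H*\Z\to H_w$ that sends the generator of $\Z$ to $ry$. In the image of a reduced word, two consecutive letters $r$ are separated by $yh$ or $hy^{-1}$ with $h\in H$, or by $h$ or $yhy^{-1}$ with $h\in H\setminus\{1\}$. None of these elements of $A$ is trivial. So $H_w\cong H*\Z$ is torsion-free. By Lemma \ref{onlyr} it contains no reversing element, and by Corollary \ref{rev} there is no Lagrangian Klein bottle in $X_w$.

\subsection{Proof of Theorems \ref{family} and \ref{main}}
A closed connected surface with no Lagrangian embedding in $\R^4$ is the sphere, a surface of odd Euler characteristic, an orientable surface of genus at least two, a non-orientable surface with $\chi\equiv2\pmod4$, or the Klein bottle. The four preceding subsections cover these cases. In each of them, the argument for a non-trivial word applies to every compatible form. The word $w$ enters only through one gluing map or one holonomy. This proves Theorem \ref{family}.

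For such a surface, an algorithm as in Theorem \ref{main}(1) would solve the word problem of $G_0$, so there is none. Every other closed connected surface embeds in a Darboux ball of any symplectic $4$-manifold, and the algorithm that always answers yes is correct. \qed

\end{document}
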